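# Limits of Cartan subalgebras are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to smooth equivalence, the singularities that occur on the varieties of limits of Cartan subalgebras of the classical Lie algebras. They are exactly the singularities of reduced equidimensional schemes of finite type over $\mathbb Q$. The same holds for smoothable components of Hilbert schemes of points and for varieties of tensors of minimal border rank. We also prove that recognizing limits of Cartan subalgebras, deciding smoothability, and deciding border rank are equivalent to approximate polynomial satisfiability. In particular, all three problems are NP-hard.

## 1. Introduction

We work over $\mathbb C$ and give closures their reduced structure. Consider three varieties defined by limits.

- $\operatorname{Red}(\mathfrak g)$ is the closure, in the Grassmannian, of the set of Cartan subalgebras of $\mathfrak g$.
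- $\mathcal H_{n,d}\subset\operatorname{Hilb}^n(\mathbb C^d)$, the *smoothable component*, is the closure of the locus of $n$ distinct points.
- $\sigma_n\subset\mathbb C^n\otimes\mathbb C^n\otimes\mathbb C^n$ is the set of tensors of border rank at most $n$.

An algebra $A=\mathbb C[z_1,\dots,z_d]/\mathfrak a$ of dimension $n$ defines a point in each ambient space. These are its regular representation in $\mathfrak{gl}_n$, its Hilbert point, and its multiplication tensor. For $\mathfrak{sl}_n$ we take the traceless part. For $\mathfrak{sp}_{2n}$, $\mathfrak{so}_{2n}$ and $\mathfrak{so}_{2n+1}$ we use the Levi subalgebra $\mathfrak{gl}_n$.

Saito [Sa] asks for a description of $\operatorname{Red}(\mathfrak g)$. He shows that it contains all abelian ideals of a Borel subalgebra whose dimension is the rank of $\mathfrak g$. Iliev and Manivel [IM, Questions B and E] ask how to recognize the points of $\operatorname{Red}(\mathfrak{sl}_n)$ and whether this variety is normal. The recognition problem for $\mathcal H_{n,d}$ is posed in [CEVV, §7].

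### Previous results

*Singularities.* The variety $\operatorname{Red}(\mathfrak{sl}_4)$ is normal with canonical singularities [IM]. The concise part of $\sigma_n$ has at worst terminal singularities for $n\le4$ [JJ]. Lee [L] showed that $\mathcal H_{9,8}$ is not Cohen–Macaulay. Ercan [Ec] showed that the isospectral cover of $\mathcal H_{n,d}$ can be non-normal.

Vakil's Murphy's law [V] holds for Hilbert function strata (Erman [Er]), and up to retraction for the whole Hilbert scheme of points (Jelisiejew [J]). These two results do not control the smoothable component.

*Complexity.* Tensor rank is NP-hard [H], and is equivalent to solving polynomial equations [SŠ, Sh]. Bläser, Ikenmeyer, Lysikov, Pandey and Schreyer [BILPS] proved NP-hardness of general orbit closure containment for tensors, and recorded the complexity of border rank as unknown.

*Approximate polynomial satisfiability* (APS) asks whether $0\in\overline{h(\mathbb C^m)}$, for a polynomial map $h$ given by a straight-line program over $\mathbb Z$. It is NP-hard and lies in PSPACE [GSS]. See [BSTW] for a recent improved upper bound.

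### New results

Write $\mathcal X\sim\mathcal X'$ if two analytic germs become isomorphic after multiplying each by a smooth germ. We allow the empty germ, which is the germ of a closed subvariety at a point outside it.

**Theorem A.** *Let $\mathcal X$ be a reduced equidimensional scheme of finite type over $\mathbb Q$, and let $x^\circ\in\mathcal X(\mathbb C)$. There is a finite local algebra $A$ with $\mathfrak m_A^3=0$ such that $(\mathcal X,x^\circ)$ is equivalent to the germ at $A$ of each of*
$$\mathcal H_{n,d},\qquad \sigma_n,\qquad \operatorname{Red}(\mathfrak g)\quad(\mathfrak g=\mathfrak{sl}_n,\ \mathfrak{sp}_{2n},\ \mathfrak{so}_{2n},\ \mathfrak{so}_{2n+1}).$$

These varieties are themselves reduced, irreducible and defined over $\mathbb Q$, so no other singularities occur. No retraction is needed in the statement. Taking a node for $\mathcal X$ shows that $\operatorname{Red}(\mathfrak{sl}_n)$ is not normal in general, which answers Question E.

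**Theorem B.** *For rational input, each of the following problems is equivalent to APS under deterministic polynomial-time many-one reductions. In particular, each is NP-hard.*

1. *Is a given $(n-1)$-dimensional abelian subalgebra of $\mathfrak{sl}_n$ a limit of Cartan subalgebras?*
2. *Is a finite commutative algebra, given by its multiplication table, smoothable?*
3. *Does a given three-way tensor have border rank at most a given number?*

*Hardness persists in (2) for local algebras with $\mathfrak m^3=0$, and in (3) for deciding whether an $n\times n\times n$ tensor has border rank at most $n$.*

Both theorems come from one construction. Let $\varphi:(N,o)\to(\mathbb C^k,0)$ be a holomorphic map on a manifold germ, and let $y\in\mathbb C^k$. Put
$$D(\varphi;y)=\text{the germ at }(o,0,y)\text{ of }\ \overline{\{(p,\,t,\,\varphi(p)/t):t\ne0\}}.$$
This is a germ, possibly empty, of the deformation to the normal cone of $\{\varphi=0\}$.

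**Theorem C.** *Let $f=(f_1,\dots,f_k)$ be integer polynomials vanishing at $x^\circ\in\mathbb C^m$, and let $y\in\mathbb C^k$. There is a graded algebra $A$ with Hilbert function $(1,d,n-d-1)$ such that*
$$(\mathcal H_{n,d},[A])\sim D(f;y).$$
*Suppose that $x^\circ=0$, that $y$ is rational, and that $f$ is given by a program all of whose gates vanish at $0$. Then $A$ is defined over $\mathbb Q$ and can be computed in polynomial time.*

**Method.** We encode $f$ in a finite set $Z_0\subset\mathbb C^d$ that imposes dependent conditions on quadrics. We encode $y$ in a space $\mathcal Q$ of quadrics through $Z_0$. This space is a candidate limit of the spaces of quadrics through nearby general sets. The leading forms of $\mathcal Q$ define $A$. A rigid "frame" inside $Z_0$ forces every smoothing of $A$ to converge, after magnification, to $(Z_0,\mathcal Q)$.

Several known ideas enter: the constructions of von Staudt and Mnëv, Tougeron's implicit function theorem, self-associated point sets, and Ruzsa–Szemerédi graphs. Rigidifying by a frame is inspired by [J]. The dimension inequality in Lemma 7.2 is the one used in border apolarity [BB]. We prove what we need of each.

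## 2. The germs $D(\varphi;y)$

We use the following moves.

- **(M1)** Pulling $\varphi$ back by a submersion preserves $D(\varphi;y)$ up to $\sim$. If $u$ is a tuple of new variables, then $D(\varphi,u;y,y')\sim D(\varphi;y)$ for every $y'$.
- **(M2)** If $U$ is a holomorphic matrix with $U(o)$ injective, then $D(U\varphi;U(o)y)\cong D(\varphi;y)$.
- **(M3)** For $v\in T_oN$ we have $D(\varphi;y+d\varphi(v))\cong D(\varphi;y)$.
- **(M4)** If $u$ is part of a coordinate system on $N$, then $D(u,\varphi;0,y)\sim D(\varphi|_{u=0};y)$.

For (M1), use $u/t$ as coordinates. For (M2), multiplication by $U$ is a closed embedding that carries one graph to the other. For (M3), use the automorphism
$$(p,t,y)\mapsto\bigl(p+tv,\ t,\ y+(\varphi(p+tv)-\varphi(p))/t\bigr).$$
For (M4), write $\varphi=\varphi|_{u=0}+Uu$ and apply (M2) and (M1).

Given finitely many submanifolds $W_g\ni o$ and vectors $v_g\in T_oN$, choose generators $\varphi_g$ of their ideals and put
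$$D(W_g;v_g)=D\bigl((\varphi_g)_g;(d\varphi_g(v_g))_g\bigr).$$
By (M2), the choice of generators does not matter.

- **(M5)** Let $W'_g\subset N\times N_g$ be submanifolds projecting submersively onto $W_g$, and let $v'_g$ project to $v_g$. Then $D(W'_g;v'_g)$, formed on $N\times\prod_gN_g$, is equivalent to $D(W_g;v_g)$.

Indeed, in suitable fibre coordinates on $N\times N_g\to N$, the manifold $W'_g$ is defined by $\varphi_g$ and some of those coordinates. So (M1) applies.

**Lemma 2.1.** *Every germ $(\mathcal X,x^\circ)$ in Theorem A is equivalent to some $D(f;y)$ with integer polynomials $f$.*

*Proof.* We may assume that $\mathcal X\subset\mathbb A^m$ has pure codimension $c$. By generic smoothness, after a rational linear change of coordinates we can choose $\phi=(\phi_1,\dots,\phi_c)$ in $I(\mathcal X)$ so that
$$\delta=\det\mathsf J,\qquad \mathsf J=(\partial\phi_i/\partial x_j)_{i,j\le c},$$
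vanishes identically on no component. By prime avoidance there is a polynomial $h$, vanishing identically on no component, with $hI(\mathcal X)\subset(\phi)$. Clear denominators and put $\gamma=\delta^2h$.

If $\gamma(x^\circ)\ne0$, the germ is smooth and we can take $f(x)=x$ at the origin of $\mathbb C$. Assume $\gamma(x^\circ)=0$. Let $\Gamma\subset\mathbb C^m\times\mathbb C^c$ be the closure of the graph of $\phi/\gamma$. It has pure dimension $m$ and contains $\mathcal X\times0$. Clearly
$$D(\gamma,\phi;1,0)\sim(\Gamma,(x^\circ,0)).$$

For $\xi\in\mathbb C^c\subset\mathbb C^m$ write
$$\phi(x+\delta h\xi)=\phi(x)+\delta h\,\mathsf J\xi+\delta^2h^2Q(x,\xi),$$
where $Q$ has order at least two in $\xi$. By the implicit function theorem, the equation
$$\xi=-\operatorname{adj}(\mathsf J)\bigl(y+hQ(x,\xi)\bigr)$$
has a solution $\xi(x,y)$ near $(x^\circ,0)$ with $\xi(x,0)=0$. Put $\tilde x=x+\delta h\xi(x,y)$. Then $\Theta(x,y)=(\tilde x,y)$ is a local automorphism that fixes $\{y=0\}$ pointwise.

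If $\phi(x)=\gamma(x)y$ and $\gamma(x)\ne0$, then $\phi(\tilde x)=0$ and $h(\tilde x)=h(x)(1+O(\xi))\ne0$. Hence $\tilde x\in\mathcal X$. So $\Theta(\Gamma)\subset\mathcal X\times\mathbb C^c$, and by dimension it is a union of local branches. It contains $\mathcal X\times0$, so it is the whole germ. ∎

## 3. From polynomials to a sparse matrix

Fix $f,x^\circ,y$ as in Theorem C, and a program computing $f$ from the inputs and $1$ using $+,-,\times$.

Replace each gate value $u$ by $\bar u=u+K$, where $K$ is a positive integer, using
$$\overline{u+v}=(\bar u+\bar v)-K,\qquad \overline{u-v}=(\bar u+K)-\bar v,$$
$$\overline{uv}=\bigl(\bar u\bar v+(K^2+K)\bigr)-K(\bar u+\bar v).$$
For large $K$, all intermediate values are nonzero at $x^\circ$. If all the original gates vanish there, $K=1$ works.

In $\mathbb P^2$, with coordinate points $e_1,e_2,e_3$, put
$$[u]_1=(1,u,0),\quad [u]_2=(1,0,u),\quad [u]_3=(0,1,-u),\quad [u,v]=(1,u,v).$$
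The first three lie on the lines $e_1e_2$, $e_1e_3$, $e_2e_3$ respectively. The following triples are also collinear:
$$\{[u]_1,[v]_3,[uv]_2\},\quad \{[u,v],e_3,[u]_1\},\quad \{[u,v],e_2,[v]_2\},\quad \{[u,v],[1]_3,[u+v]_1\}.$$

Start with $e_1,e_2,e_3$, and with the points $[1]_1,[1]_2,[\bar x_i]_1$ on their coordinate lines. The listed collinearities let us copy values between the three lines, multiply, add and subtract. So we can run the program geometrically. Each new point gets a new *label* and is the intersection of two distinct lines spanned by earlier points.

Call each collinearity used a *condition*. Add the *output conditions* $\{[\bar f_j]_1,[K]_2,[1]_3\}$, whose determinants are the $f_j$. At $x^\circ$ every condition holds and involves three distinct points of $\mathbb P^2$.

Now take ten copies of each condition, and make the following definitions.

- A **node** is a copy of a condition together with one of its three labels.
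- A **cloud** is the set of all nodes with a given label. It has at least ten elements.
- A **link** is either a *triple* (the three nodes of one copy) or an *edge* (any two nodes of one cloud).

Each node lies in exactly one triple, and two nodes share at most one link.

Let $V_0$ be the matrix with three rows whose column at a node is the vector of its label at $x^\circ$. Let $M_0$ be the node-by-link matrix whose column at a link $c$ is the linear dependency among the vectors of the nodes of $c$. Use $(1,-1)$ for edges, and the same coefficients for all copies of a condition. Then $V_0M_0=0$, and $(M_0)_{gc}\ne0$ exactly when $g\in c$.

Put $L=\ker M_0$. Let $P_0$ be a matrix whose columns are a basis of $L$, followed by any number of zero columns. Below, $V$ and $P$ range over all matrices near $V_0$ and $P_0$, while $M$ ranges over matrices near $M_0$ with the same support.

**Lemma 3.1.** *(a) The left kernel of $M_0$ is the row space of $V_0$. Every diagonal matrix preserving it is scalar.*

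*(b) By solving linear equations one can find a matrix $Y$, zero in the added columns, such that $D(MP;Y)\sim D(f;y)$.*

*Proof.* (a) A left kernel vector is constant on clouds. It is determined by its values at $e_1,e_2,e_3$, since every other point lies on a line through earlier points. This proves the first claim. If $V_0\operatorname{diag}(\tau)=\gamma V_0$, then $e_1,e_2,e_3,e_1+e_2,e_1+e_3$ are eigenvectors of $\gamma$. So $\gamma$ is scalar and $\tau$ is constant.

(b) Let $W_c$ be the submanifold of matrices $V$ whose columns indexed by $c$ are dependent. If $c$ is a copy of the $j$th output condition, let $v_c$ move its node $[\bar f_j]_1$ with velocity $(0,y_j,0)$. Put $v_c=0$ for all other links.

We claim that $D(W_c;v_c)\sim D(f;y)$. Pass from vectors to points of $\mathbb P^2$ by (M1). Apply (M4) to a spanning tree in each cloud, so that each cloud becomes one point. Discard zero and repeated equations by (M2).

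The determinants of the non-output conditions are now part of a coordinate system, because the conditions imposed on each successive point are independent in that point. Their zero set is locally $PGL_3\times\mathbb C^m$. On it, the $j$th output determinant is $f_j(x)$ times a unit with value $1$ at the base point. The claim follows from (M4), (M2) and (M1).

By (M5), with the columns of $M$ as the extra variables, $D(W_c;v_c)\sim D(VM;X)$. Here column $c$ of $X$ is $v_c$ times column $c$ of $M_0$. Since $V_0$ has rank three, we can choose $Y$, zero in the added columns, with
$$V_0Y=XP_0.$$

Choose invertible holomorphic matrices $U(M)$ and $U'(M)$ with
$$UMU'=\operatorname{diag}(1,\Delta(M)),\qquad \Delta(M_0)=0.$$
Substitute $P=U'\binom{P_1}{P_2}$ and $V=(V_1,V_2)U$. At the base point, $P_1$ and $V_1$ vanish, $P_2$ has full row rank, and $V_2$ is invertible. By (M2), our two germs become
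$$D(P_1,\Delta P_2;Y_1,Y_2)\qquad\text{and}\qquad D(V_1,V_2\Delta;X_1,X_2),$$
where $V_2Y_2=X_2P_2$ at the base point. Put $y'=V_2^{-1}X_2$ there, so that $Y_2=y'P_2$. By (M2) and (M1), both germs are equivalent to $D(\Delta;y')$. ∎

## 4. A configuration with prescribed quadratic relations

Call the elements of $L$ *flows*. Each link $c$ gives a coordinate functional $p_c\in L^*$. At a node $g$ put $p_{gc}=(M_0)_{gc}\,p_c$, so that $\sum_{c\ni g}p_{gc}=0$.

At each node choose two *special* edges $a_1,a_2$. Call the other $r=r_g\ge8$ links at $g$ *ordinary*. For each ordinary link define a **twin**
$$p'_{gc}=p_{gc}+u_g,\qquad u_g=p_{ga_1}+\frac{p_{ga_2}}{r-1}.$$
Let $T=\{p_i\}$ consist of all the $p_c$ and all twins. Let $T_g$ consist of the $2r+2$ of them that belong to $g$. Direct expansion gives
$$\sum_{c\text{ ordinary}}\bigl((p'_{gc})^2-p_{gc}^2\bigr)=(r-2)\Bigl(p_{ga_1}^2-\frac{p_{ga_2}^2}{(r-1)^2}\Bigr).$$
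Write this relation as $\sum_i\lambda_{gi}p_i^2=0$. The vector $\lambda_g\in\mathbb C^T$ has support exactly $T_g$. The $\lambda_g$ are independent, as one sees on the twins. Let $\Lambda$ be their span. We write $\langle T^2\rangle$ and $\langle T_g^2\rangle$ for the spans of the squares.

A flow *touches* $g$ if it is nonzero on a link containing $g$. Otherwise it *misses* $g$, and then it vanishes on $T_g$. There are two kinds of **short flow**:

- a *triangle*, supported on three edges forming a triangle in a cloud;
- a *prism*, supported on two copies of a condition and the three edges joining corresponding nodes.

We need two facts.

**(F1)** Each link $c$ lies in the support of at least eight short flows, no two of which touch a common node outside $c$. In particular, their supports meet only in $c$.

**(F2)** For distinct links $c,c'$ at a node $h$ there is a *$(c,c')$-flow*, with value $1$ on $p_{hc}$, value $-1$ on $p_{hc'}$, and value $0$ on the other links at $h$.

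For (F1), vary the third node of a triangle or the second copy of a prism. For (F2) with two edges, take a triangle. If $c$ is the triple and $c'=\{h,v\}$, take a prism from $c$ to another copy $\bar c\not\ni v$. Then cancel its edge at $h$ with a triangle through $v$. This flow touches only $c\cup c'\cup\bar c$, and $\bar c$ can be chosen to avoid any seven further nodes.

By (F2), the span of $T_g$ has dimension $r+1$.

**Lemma 4.1.**

*(a) Every linear relation among the squares $p_i^2$ lies in $\Lambda$.*

*(b) If $\sum\mu_ip_i^2$ vanishes on all products of two short flows missing $g$, then $\mu\in\Lambda+\mathbb C^{T_g}$.*

*(c) No vector of $T\setminus T_g$ lies in the span of $T_g$. The vectors of $T$ are pairwise non-proportional.*

*(d) If $0\ne\zeta^2\in\langle T^2\rangle$, then $\zeta$ is proportional to a vector of $T$. If $p\in T$ and $p\zeta\in\langle T^2\rangle$, then $\zeta\in\mathbb Cp$.*

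*Proof.* **Parts (a) and (b).** We prove (b). The same argument with no node excluded proves (a).

Fix $h\ne g$, and call a link at $h$ *free* if it does not contain $g$. At most one link at $h$ is not free. Two disjoint pairs of free links give two flows as in (F2). We can build them from short flows missing $g$, so that they touch no common node except $h$. Their product then vanishes on $T$ away from the twins of $h$.

Let $\mu'_c$ be the coefficient of the twin $p'_{hc}$. Take a free special edge $a$ and distinct free ordinary links $c,c',c''$. The pairs $(a,c'')$ and $(c,c')$ give $\mu'_c=\mu'_{c'}$. After subtracting a multiple of $\lambda_h$, we have $\mu'_c=0$ for all free ordinary $c$. If an ordinary link $c$ is not free, the pairs $(a_1,c')$ and $(a_2,c'')$ then give $\mu'_c=0$ as well.

Do this for every $h\ne g$. For a link $c\not\ni g$, two flows from (F1) that miss $g$ now give $\mu_c=0$. This proves (b).

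**Parts (c) and (d) inside one node.** Let $\epsilon_1,\dots,\epsilon_r$ be the ordinary vectors $p_{gc}$, and put $\epsilon_0=-p_{ga_1}$ and $u=u_g$. The $\epsilon_i$ form a basis of the span of $T_g$. Up to scalars,
$$T_g=\{\epsilon_i,\ \epsilon_i+u:\ 0\le i\le r\}.$$
Here $u=\sum\nu_i\epsilon_i$, with $\nu_0=-\frac{r-2}{r-1}$ and $\nu_i=-\frac1{r-1}$ for $i>0$. So these vectors are pairwise non-proportional.

Let $s$ be the sum of the coordinates in this basis. Then $s(u)=-2$, and
$$\langle T_g^2\rangle=\langle\epsilon_0^2,\dots,\epsilon_r^2\rangle\oplus u\cdot\ker s.$$
Note that multiplication by $u$ is injective modulo the $\epsilon_i^2$.

Suppose $\zeta=\sum\zeta_i\nu_i\epsilon_i$ has $\zeta^2\in\langle T_g^2\rangle$. Then $\zeta_i\zeta_j$ has the form $x_i+x_j$ for $i\ne j$. So for distinct indices,
$$(\zeta_i-\zeta_j)(\zeta_k-\zeta_l)=0.\tag{4.1}$$
Thus all but at most one of the $\zeta_i$ are equal, and $\zeta=\alpha\epsilon_i+\beta u$. The condition involving $s$ becomes $\beta(\alpha-\beta)=0$, as required.

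Suppose instead that $p\zeta\in\langle T_g^2\rangle$, with $p=\epsilon_i$ or $\epsilon_i+u$. The polarization of (4.1) gives $\zeta_k=\zeta_l$ for $k,l\ne i$. So $\zeta\in\mathbb Cp+\mathbb Cu$. Since $s(p)=\pm1$, we have $pu\notin\langle T_g^2\rangle$. Hence $\zeta\in\mathbb Cp$.

**Part (c) in general.** If $p_i\notin T_g$ lies in the span of $T_g$, then (b) puts the $i$th unit vector in $\Lambda+\mathbb C^{T_g}$. This is impossible, because a nonzero multiple of $\lambda_h$ with $h\ne g$ is nonzero on every twin of $h$.

**Part (d) in general.** If $p\in T_g$ and $p\zeta\in\langle T^2\rangle$, then (b) gives $p\zeta\in\langle T_g^2\rangle$. So $\zeta$ lies in the span of $T_g$, and the one-node case applies.

Now let $0\ne\zeta^2=\sum\mu_ip_i^2$, so that for all flows
$$\zeta(\ell)\zeta(\ell')=\sum_i\mu_i\,\ell(p_i)\ell'(p_i).\tag{4.2}$$

*Case 1: at each node, all twin coefficients are equal.* Modulo $\Lambda$ we may assume they are zero. Suppose $\mu_c,\mu_{c'}\ne0$ for two different links. By (4.2), $\zeta$ is nonzero on all the flows given by (F1) for $c$ and for $c'$. Choose one for $c$ that vanishes on $c'$. Its support has at most five links, so it is disjoint from the support of one of the flows for $c'$. This contradicts (4.2). Hence $\zeta^2$ is a multiple of a single $p_c^2$.

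*Case 2: $\mu'_c\ne\mu'_{c'}$ at some node $h$.* Write $a_j=\{h,v_j\}$ for its special edges. Fix a $(c,c')$-flow $\ell^*$ as in (F2) that misses $v_1$ and $v_2$. It misses at least five other nodes $v$ of the cloud of $h$. By (4.2), $\zeta$ is nonzero on $\ell^*$ and on all the triangles $hv_jv$. Therefore $\zeta$ kills every flow that touches no node in common with one of these.

A short flow touches at most three nodes of a cloud. So $\zeta$ kills every short flow that misses $h$ and at least one of $v_1,v_2$. It also kills a triangle $v_1v_2v$, by comparison with $\ell^*$.

These flows span all short flows missing $h$. Indeed, any other triangle on the edge $v_1v_2$ is a sum of triangles through $v$. A prism on that edge is a sum of two prisms through a third copy not containing $h$, plus triangles. By (b), $\zeta^2\in\langle T_h^2\rangle$, and the one-node case applies. ∎

Choose a flow $\ell_0$ that vanishes at no vector of $T$. Rescale the vectors so that $\ell_0(p_i)=1$, and adjust the $\lambda_{gi}$, the columns of $M_0$ and the rows of $P_0$ accordingly. This does not affect Lemma 3.1. From now on $T\subset\mathbb C^{b_0}$, where $b_0=\dim L-1$, and $L$ is the space of affine functions on $\mathbb C^{b_0}$. We record one more fact.

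**(F3)** The vectors $\lambda_g\ell=(\lambda_{gi}\ell(p_i))_i$, for $\ell\in L$, are exactly the linear dependencies among the vectors of $T_g$. As $g$ varies, they span all dependencies among $T$.

They are dependencies by the quadratic relation, and both spaces have dimension $r+1$. They include row $g$ of $M_0$ and the definitions of the twins of $g$, which gives the second claim.

## 5. The frame and the algebra

Put
$$b=b_0+|T|,\qquad \kappa_2=\binom{b+2}2,\qquad \kappa_3=\binom{b+2}3,\qquad \kappa=2(\kappa_2+\kappa_3).$$
Let $q$ be the least prime greater than $3\kappa+2b+8$.

On the vertex set $\{0,1,2\}\times\mathbb F_q^2$, which has three *parts*, define **blocks**
$$\{(0,x),\ (1,x+a),\ (2,x+2a)\},\qquad x\in\mathbb F_q^2,\quad a\in\Pi=\{(s,s^2):s\in\mathbb F_q\}.$$
Two distinct vertices are *adjacent* if they share a block, which is then unique. Each vertex lies in $q$ blocks.

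For $a,a',a''\in\Pi$, the equation $a+a'=2a''$ forces $a=a'=a''$. A nonzero vector has at most one representation $a-a'$. For fixed distinct nonzero $\mu,\mu'$, any vector has at most two representations $\mu a-\mu'a'$. It follows that:

- every triangle of the graph is a block;
- two distinct vertices have at most two common neighbours;
- the two-step paths from a vertex, through a fixed other part and back to its own part, reach $q(q-1)$ distinct new vertices.

Let $d=3q^2$, and let $\mathcal P=\mathbb C[z_i]$ have one variable for each vertex. Fix a set $\mathcal B$ of $b$ vertices in part $0$. Identify the corresponding coordinate subspace $B\subset\mathbb C^d$ with $\mathbb C^{b_0}\times\mathbb C^T$, and place $T$ in the first factor. For $i\in T$, write $w_i$ for the coordinates on the second factor and $\mathbf w_i$ for its basis vectors.

With $e_k$ now denoting the standard basis of $\mathbb C^d$, the **frame** is
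$$S=\{e_k:k\notin\mathcal B\}\cup\{e_i+e_j+e_k:\{i,j,k\}\text{ a block}\}.$$
Put $Z_0=S\cup T$ and $n=|Z_0|$. Let $\tilde J\subset\mathcal P_{\le2}$ be spanned by

- $z_iz_j$, for distinct nonadjacent $i,j$ not both in $\mathcal B$;
- $z_i^2-z_i$, for $i\notin\mathcal B$;
- $z_i(z_j-z_k)$, for blocks $\{i,j,k\}$.

By the *leading form* of an element of $\mathcal P_{\le2}$ we mean its part of degree two. Let $J$ be the space of leading forms of $\tilde J$. A basis of $\mathcal P_2/J$ consists of the monomials in the $\mathcal B$-variables and one class $[\pi]$ for each block $\pi$.

**Lemma 5.1.** *(a) The quadrics $\tilde J$ cut out $S\sqcup\bar B$ in $\mathbb P^d$, with reduced structure in $\mathbb C^d$.*

*(b) The set $S$ affinely spans $\mathbb C^d$. Every function on $S$ is given by a quadratic form in the $z_k$ with $k\notin\mathcal B$.*

*(c) For $k\notin\mathcal B$ we have $z_k\mathcal P_2\subset\mathcal P_1J$.*

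*Proof.* (a) The equations vanish on $S\cup B$. Near a solution with $z_k\ne0$ for some $k\notin\mathcal B$, we are in the affine chart and $z_k=1$. The coordinates outside $\mathcal B$ are locally constant, equal to $0$ or $1$. The other coordinates not adjacent to $k$ vanish. In each block through $k$ the two remaining coordinates agree, and they are nonzero in at most one such block. So the solution is a reduced point of $S$. All other solutions lie in $\bar B$, and near $B$ the equations $z_k^2=z_k$ give $z_k=0$.

(b) An affine function vanishing at $e_i,e_j,e_k,e_i+e_j+e_k$ has zero constant term. Applying this to a block that avoids $\mathcal B$ quickly gives the first claim. For the second, use the squares $z_k^2$ and, for each block, a product of two of its variables outside $\mathcal B$.

(c) Consider a cubic monomial divisible by $z_k$. If no two of its vertices are adjacent, it lies in $\mathcal P_1J$. Otherwise it is congruent to $z_m[\pi]$ for some vertex $m$ and block $\pi$. If $m\notin\pi$, some $i\in\pi\setminus\mathcal B$ is not adjacent to $m$, and we use $z_mz_i\in J$. If $m\in\pi$, the monomial is congruent to the product of the three variables of $\pi$, and hence to $z_i^2z_j$ with $i\in\pi\setminus\mathcal B$. ∎

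We now insert $y$. Give $P_0$ enough zero columns that its rows are the homogeneous coordinates in $\mathbb C^{d+1}$ of the points $p_c$. Take $Y$ from Lemma 3.1. Its rows $Y_g$ lie in $L^*$.

For each node choose vectors $\hat v_{gc}\in L^*$ with $\sum_c(M_0)_{gc}\hat v_{gc}=Y_g$. Let $v_{gc}=\hat v_{gc}-\ell_0(\hat v_{gc})p_c$ be the induced tangent vector to $\mathbb C^{b_0}$ at $p_c$. Put $v_{gi}=0$ for twins. Define $\eta_g\in\mathcal P_{\le2}^*$ by
$$\eta_g(F)=\sum_{i\in T_g}\lambda_{gi}\,dF_{p_i}(v_{gi}+\mathbf w_i).$$
Since $w_j$ vanishes on $T$,
$$\eta_g(w_j\ell)=\lambda_{gj}\,\ell(p_j)\qquad(\ell\in\mathcal P_{\le1}).\tag{5.1}$$

Identify evaluation at a point $p$ with $p^2\in\mathcal P_{\le2}^*$. Put
$$E=\langle p^2:p\in Z_0\rangle+\langle\eta_g:g\text{ a node}\rangle,\qquad \mathcal Q=E^\perp\subset\mathcal P_{\le2}.$$
Let $I$ be the space of leading forms of $\mathcal Q$. **The algebra in Theorem C is**
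$$A=\mathcal P/(I+\mathcal P_{\ge3}).$$

Let $\mathcal N_g\subset\mathcal P_{\le2}^*$ be the annihilator of all products of two affine functions vanishing on $T_g$.

**Lemma 5.2.** *(a) $\dim E=\dim A=n$, and $\tilde J\subset\mathcal Q$.*

*(b) The quadrics $\mathcal Q$ cut out the reduced scheme $Z_0$ in $\mathbb P^d$.*

*(c) $E\cap\mathcal N_g=\langle T_g^2\rangle\oplus\mathbb C\eta_g$.*

*Proof.* In an element of $E$, the coefficients of the points of $S$ are detected by quadratic forms in the $z_k$ with $k\notin\mathcal B$. Once these vanish, the coefficient of $\eta_h$ is detected by (5.1), with $j$ a twin of $h$ and $\ell(p_j)\ne0$.

(a) This observation and Lemma 4.1(a) give $\dim E=n$. Since $S$ spans, $\mathcal Q$ maps isomorphically onto $I$, so $\dim A=n$. The $\eta_g$ depend only on restriction to $B$, so $\tilde J\subset\mathcal Q$.

(b) By Lemma 5.1(a) we need only examine $\bar B$, where no points of $S$ contribute. If $\zeta\in\bar B$ and $\zeta^2\in E$, evaluation at $w_j^2$ gives $w_j(\zeta)=0$ for all $j$. By (5.1), no $\eta_h$ occurs in $\zeta^2$.

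A tangent vector at $p\in T$ gives an element $p\zeta\in E$. Evaluate it at $w_j\ell$, with $p_j\ne p$ a twin of $h$ and $\ell(p)=0\ne\ell(p_j)$. Again no $\eta_h$ occurs. In both cases Lemma 4.1(d) finishes the proof.

(c) The right side is contained in the left. In an element of the left side, no point of $S$ occurs. No $\eta_h$ with $h\ne g$ occurs either, since by Lemma 4.1(c) we can take $\ell$ in (5.1) vanishing on $T_g$. Now apply Lemma 4.1(b). ∎

## 6. Limits of spans

Let $N=(\mathbb C^d)^{Z_0}$ be the space of labelled configurations, with variable points $\tilde p_i$. Let
$$\Sigma\subset N\times\operatorname{Gr}(n,\mathcal P_{\le2}^*)$$
be the closure of the set of pairs $(Z,\langle Z^2\rangle)$ whose $n$ squares are independent. Put $\xi_0=(Z_0,E)$.

For each node fix a complement $C_g$ to $\langle T_g^2\rangle$ in $\mathcal P_{\le2}^*$ that contains $\eta_g$. The squares of $T_g$ satisfy only one relation. So, holding one coefficient fixed, there are unique holomorphic functions $\tilde\lambda_{gi}$ near $Z_0$, extending $\lambda_{gi}$, such that
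$$\rho_g:=\sum_{i\in T_g}\tilde\lambda_{gi}\,\tilde p_i^{\,2}\in C_g.$$

**Lemma 6.1.** *Let $\mathfrak t_g$ be the ideal generated by the coefficients of $\rho_g$, and let $\mathfrak m$ be the maximal ideal at $Z_0$.*

*(a) If $\ell,\ell'\in\mathcal P_{\le1}$ vanish on $T_g$, then $\rho_g(\ell\ell')\in\mathfrak m\mathfrak t_g$.*

*(b) $D\bigl((\rho_g);(\eta_g)\bigr)\sim D(f;y)$.*

*Proof.* Put $k=r_g+1$. Temporarily let the $2k$ points be arbitrary nearby vectors, and let their coefficients be an arbitrary nearby diagonal matrix $\lambda$. Write the vectors as the rows of a matrix $(G,H)$. Here $H$ contains the coordinates that vanish on $T_g$, and $G$ has size $2k\times k$ and rank $k$. The relation among the squares reads
$$G^t\lambda G=0,\qquad G^t\lambda H=0,\qquad H^t\lambda H=0.$$

Complete $G$ to an invertible matrix $(G,G')$ and write $H=GH_1+G'H_2$. At the base point, $H_1$ and $H_2$ vanish and $G^t\lambda G'$ is invertible. So the first two equations generate the same ideal as the entries of the symmetric matrix $G^t\lambda G$ and of $H_2$. These entries have independent differentials. Moreover,
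$$H^t\lambda H=(H^t\lambda G)H_1+(H^t\lambda G')H_2$$
lies in the product of this ideal with the maximal ideal. This proves (a).

It also shows that the solutions form a manifold on which the vectors have rank $k$. Dividing by the rescalings of the vectors and of $\lambda$, we see that $\mathfrak t_g$ defines a submanifold $W_g\subset N$.

On $W_g$ the $k+1$ link points at $g$ are dependent. The manifold $W_g^{\rm link}$ of such dependent tuples is locally a single $PGL_{d+1}$-orbit. The projection $W_g\to W_g^{\rm link}$ is equivariant, so it is a submersion.

Since $\eta_g\in C_g$, it is the derivative of $\rho_g$ along $(v_{gi}+\mathbf w_i)_i$. Remove the common vector $(\mathbf w_i)_i$ by (M3). Forget the twins and the frame by (M5) and (M1). We obtain $D(W_g^{\rm link};(v_{gc})_c)$.

Now pass from points to vectors by (M1), and introduce the rows of $M$ by (M5). The result is $D(MP;Y)$, and Lemma 3.1(b) gives (b). ∎

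**Proposition 6.2.** *We have $(\Sigma,\xi_0)\sim D(f;y)$.*

*Suppose $\xi_0\in\Sigma$. Let $(R,\mathfrak m)$ be its local ring, and let $\mathcal E\subset\mathcal P_{\le2}^*\otimes R$ be the tautological direct summand. Then there is a single nonzerodivisor $t\in\mathfrak m$ such that, for all $g$,*
$$\rho_g=t\,\tilde\eta_g,\qquad \tilde\eta_g\in\mathcal E,\qquad \tilde\eta_g(\xi_0)=\eta_g.$$

*Proof.* Assume first that $\xi_0\in\Sigma$, and extend the ideals $\mathfrak t_g$ to $R$.

*Each $\mathfrak t_g$ is principal.* Since $\rho_g$ lies in the summand $\mathcal E$, it lies in $\mathfrak t_g\mathcal E$. By Lemmas 6.1(a) and 5.2(c), its class modulo $\mathfrak m\mathfrak t_g$ lies in
$$(E\cap\mathcal N_g\cap C_g)\otimes\mathfrak t_g/\mathfrak m\mathfrak t_g=\eta_g\otimes\mathfrak t_g/\mathfrak m\mathfrak t_g.$$
By Nakayama's lemma, $\mathfrak t_g=(t_g)$ and $\rho_g=t_g\tilde\eta_g$ with $\tilde\eta_g(\xi_0)=\eta_g$. The element $t_g$ is a nonzerodivisor, because $\rho_g\ne0$ on a dense open subset of $\Sigma$.

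*The $t_g$ agree up to factors in $1+\mathfrak m$.* Let $\mathfrak t=\sum_g\mathfrak t_g$. Choose a subset $T'\subset T$ that is a basis of $L^*$. Correct each $w_j$ by an element of $L\otimes\mathfrak m$ to get an affine function $\tilde w_j$ that vanishes at $\tilde p_i$ for $i\in T'$. For all $g$ and all $\ell\in L$,
$$\sum_i\tilde\lambda_{gi}\,\ell(\tilde p_i)\,\tilde w_j(\tilde p_i)=t_g\,\tilde\eta_g(\tilde w_j\ell).\tag{6.1}$$
Regard these as linear equations in the values $\tilde w_j(\tilde p_i)$ for $i\in T\setminus T'$. By (F3), their matrix is injective modulo $\mathfrak m$. Hence all these values lie in $\mathfrak t$.

Let $\chi$ be any linear functional on $\mathfrak t/\mathfrak m\mathfrak t$. Put $\tau_g=\chi(t_g)$ and $\Omega_{ji}=\chi(\tilde w_j(\tilde p_i))$. Applying $\chi$ to (6.1) and using (5.1) gives
$$\Omega(\lambda_g\ell)=\tau_g\,\lambda_g\ell.$$
By (F3), row $g$ of $M_0$ is therefore an eigenvector of $\Omega$ with eigenvalue $\tau_g$. So $\operatorname{diag}(\tau_g)$ preserves the left kernel of $M_0$. By Lemma 3.1(a), all the $\tau_g$ are equal.

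Thus all the $t_g$ agree modulo $\mathfrak m\mathfrak t$. By Nakayama's lemma, any one of them, say $t$, generates $\mathfrak t$, and $t_g\in t(1+\mathfrak m)$. Absorbing these units into the $\tilde\eta_g$ proves the second assertion.

*Comparison of germs.* Write $D=D((\rho_g);(\eta_g))$. The second assertion gives a map
$$(\Sigma,\xi_0)\times(\mathbb C,1)\to D,\qquad(\xi,u)\mapsto\bigl(Z,\ ut,\ (\tilde\eta_g/u)_g\bigr).$$
In particular, $D$ is nonempty if $\xi_0\in\Sigma$.

Conversely, suppose $D$ is nonempty. Omit one twin at each node. The squares of the remaining points of $Z_0$, together with the $\eta_g$, form a basis of $E$. Send a point $(Z,t',\eta')\in D$ to $Z$ together with the span of the corresponding squares and the $\eta'_g$. For $t'\ne0$ this span is $\langle Z^2\rangle$. So we obtain a holomorphic map $D\to\Sigma$, and $\xi_0\in\Sigma$.

The parameter $u$ is recovered as the ratio of a nonzero coordinate of $\tilde\eta_g$ to the same coordinate of $\eta'_g$. The two maps are inverse on dense open sets, hence everywhere. Lemma 6.1(b) completes the proof. ∎

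## 7. Rigidity of the frame

For $F\in I$ let $\tilde F=F+\alpha_0(F)+\beta_0(F)$ be its lift to $\mathcal Q$, with $\alpha_0(F)\in\mathcal P_1$ and $\beta_0(F)\in\mathbb C$. Let $\mathcal Q^+\supset\mathcal Q$ be the space of all quadrics vanishing on $S$, and let $I^+$ be its space of leading forms. Lemma 5.1 and a dimension count give
$$\dim\mathcal Q^+/\tilde J=\dim I^+/J=\kappa_2,\qquad \dim\mathcal P_3/\mathcal P_1I\le\kappa_3.\tag{7.1}$$

A *syzygy* is an element $\mathbf s=\sum\ell_a\otimes F_a\in\mathcal P_1\otimes I$ with $\sum\ell_aF_a=0$. For a linear map $\theta:I\to\mathcal P_{\le1}$ put $\theta\langle\mathbf s\rangle=\sum\ell_a\theta(F_a)$.

- The *defect* of $\alpha:I\to\mathcal P_1$ is the rank of $\mathbf s\mapsto\alpha\langle\mathbf s\rangle\in\mathcal P_2/I^+$.
- The *defect* of $\beta:I\to\mathbb C$ is the rank of $\mathbf s\mapsto\beta\langle\mathbf s\rangle\in\mathcal P_1$.

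The map $\alpha_0$ has defect zero, because $\tilde{\mathbf s}:=\sum\ell_a\tilde F_a$ lies in $\mathcal Q^+$. Each directional derivative $\partial_v$ has defect zero by the product rule. Also, by (7.1), $\tilde{\mathbf s}\in\mathcal Q$ for all $\mathbf s$ in a subspace of codimension at most $\kappa_2$.

**Lemma 7.1.** *(a) If $\alpha$ has defect at most $\kappa/2$, then $\alpha=x\alpha_0+\partial_v$ for some $x\in\mathbb C$ and $v\in\mathbb C^d$.*

*(b) If $\beta$ has defect at most $\kappa/2$, then $\beta=0$.*

*Proof.* (a) Let $\mathcal K\subset\mathcal P_2/J$ be spanned by $I^+$ and all the $\alpha\langle\mathbf s\rangle$. It has dimension at most $\kappa$, and it does not change when we subtract $x\alpha_0+\partial_v$ from $\alpha$. Quadratic forms below are taken modulo $J$.

**Claim 1.** *Fix vertices $i,j$, possibly equal, and $\ell=\sum\ell_mz_m$. Suppose that $z_k\ell\in\mathcal K+z_j\mathcal P_1$ for every $k\notin\mathcal B\cup\{i,j\}$ not adjacent to $i$. Then $\ell\in\langle z_i,z_j\rangle$.*

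Form the matrix whose columns are these $k$, whose rows are the blocks $\pi\not\ni j$, and whose entries are the coefficients of $[\pi]$ in $z_k\ell$. Its rank is at most $\kappa$, and each row has at most three nonzero entries. So it has at most $3\kappa$ nonzero columns. Call the indices of its zero columns *good*.

Any vertex $l\ne i,j$ has at most $3\kappa+b+4<q$ neighbours that are not good. So it lies in a block $\{l,k,m\}$ with $k,m$ good. This gives $\ell_l+\ell_k=\ell_l+\ell_m=0$. If $l$ is itself good, then also $\ell_k+\ell_m=0$, so $\ell_l=0$. Thus all good coefficients vanish, and in general $\ell_l=-\ell_k=0$. This proves Claim 1.

**Claim 2.** *Delete from the graph a subset of $\mathcal B$, possibly one vertex with all its neighbours, and the edges of all blocks $\pi$ with $[\pi]\in\mathcal K$. The remaining graph is connected.*

There are at most $\kappa$ such blocks. Start at a remaining vertex and fix another part. At most $\kappa+b+2$ of the $q$ steps into that part are unavailable. Among the steps back, at most $\kappa$ use deleted edges and at most $q+b+1$ end at deleted vertices. So we reach at least
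$$(q-\kappa-b-2)(q-1)-\kappa-q-b-1>q^2/2$$
vertices of the starting part. Any two remaining vertices of one part are therefore connected, and each has neighbours in the other parts. This proves Claim 2.

We now determine $\alpha$ in five steps.

1. Let $z_iz_j\in J$. The syzygies $z_k\otimes z_iz_j-z_j\otimes z_iz_k$ and Claim 1 give $\alpha(z_iz_j)\in\langle z_i,z_j\rangle$.

2. For $i\ne j$ write $\alpha(z_iz_j)=a_{ij}z_j+a_{ji}z_i$. Suppose $z_iz_j,z_iz_k\in J$, where $j,k\ne i$ are distinct vertices of a block $\pi$. The same syzygy gives $(a_{ij}-a_{ik})[\pi]\in\mathcal K$. By Claim 2, $a_{ij}=v_i$ is independent of $j$. After subtracting $\partial_v$, the map $\alpha$ kills all squarefree monomials in $J$.

3. Let $\pi=\{i,j,k\}$ be a block and $F_i=z_i(z_j-z_k)$. The syzygies $z_m\otimes F_i-(z_j-z_k)\otimes z_iz_m$ and Claim 1 give $\alpha(F_i)\in\mathbb Cz_i$. The three cyclic versions of $F_i$ sum to zero, so $\alpha$ kills all three.

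4. For $j\notin\mathcal B$ write $\alpha(z_j^2)=-x_jz_j$. If $j,k\in\pi\setminus\mathcal B$, the syzygy $z_i\otimes(z_j^2-z_k^2)-(z_j+z_k)\otimes F_i$ gives $(x_k-x_j)[\pi]\in\mathcal K$. By Claim 2, $x_j=x$ is constant. After subtracting $x\alpha_0$, we have $\alpha|_J=0$.

5. For any $F\in I$, Lemma 5.1(c) now gives $z_k\alpha(F)\in\mathcal K$ for all $k\notin\mathcal B$. Claim 1, applied with two different choices of $i=j$, gives $\alpha(F)=0$.

(b) If $(x,v)\ne0$, then $x\alpha_0+\partial_v$ has rank at least two, as one sees on the monomials of $J$. Now apply (a) to $\ell\cdot\beta$ for a nonzero linear form $\ell$. This map has rank at most one, so it is zero. ∎

A *dilation* is a map $p\mapsto cp+v$ of $\mathbb C^d$ with $c\ne0$. Dilations act on spaces of quadrics without changing their leading forms. On a space $\{F+\alpha(F)+\beta(F)\}$, scaling by $c$ replaces $(\alpha,\beta)$ by $(c\alpha,c^2\beta)$. Translation by $v$ replaces $\alpha$ by $\alpha-\partial_v$.

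**Lemma 7.2.** *(a) Let $\mathcal Q'\subset\mathcal P_{\le2}$ map isomorphically onto $I$. Suppose that $\mathcal P_{\le1}\mathcal Q'$ has codimension at least $n$ in $\mathcal P_{\le3}$. Then $\mathcal Q'$ is a dilate of $\mathcal Q$ or a translate of $I$.*

*(b) Suppose $\xi_0\in\Sigma$. If the space of leading forms of $\mathcal E^\perp$ is constant along a Zariski tangent vector at $\xi_0$, then that vector is tangent to the dilation orbit.*

*Proof.* (a) Put $\mathcal Q''=(\mathcal P_{\le1}\mathcal Q')\cap\mathcal P_{\le2}$. By (7.1) and the hypothesis, $\dim\mathcal Q''/\mathcal Q'\le\kappa_3$.

Write $\mathcal Q'=\{F+\alpha(F)+\beta(F)\}$. Every $\alpha\langle\mathbf s\rangle$ is the leading form of an element of $\mathcal Q''$, so $\alpha$ has defect at most $\kappa_3$. By Lemma 7.1(a), after a dilation we have $\alpha=\alpha_0$ or $\alpha=0$. Renaming the constant term, we get
$$\mathcal Q'=\{\tilde F+\beta(F)\}\qquad\text{or}\qquad\mathcal Q'=\{F+\beta(F)\}.$$

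The space $\mathcal Q''\cap\mathcal P_{\le1}$ has dimension at most $\kappa_3$. In the second case it contains every $\beta\langle\mathbf s\rangle$. In the first case it contains $\beta\langle\mathbf s\rangle$ plus a constant whenever $\tilde{\mathbf s}\in\mathcal Q$. So $\beta$ has defect at most $\kappa_2+\kappa_3$, and $\beta=0$.

(b) The tangent vector consists of points $p+\varepsilon\dot p$ and of quadrics $\tilde F+\varepsilon\theta(F)$ vanishing on them, where $\varepsilon^2=0$ and $\theta:I\to\mathcal P_{\le1}$.

Suppose $\tilde{\mathbf s}=\tilde G\in\mathcal Q$. Then both $\tilde G+\varepsilon\theta\langle\mathbf s\rangle$ and $\tilde G+\varepsilon\theta(G)$ vanish on the deformed points. Hence
$$\theta\langle\mathbf s\rangle-\theta(G)\in\mathcal Q^+.\tag{7.2}$$
So the $\mathcal P_1$-component of $\theta$ has defect at most $\kappa_2$. By Lemma 7.1(a), after subtracting an infinitesimal dilation, $\theta$ takes values in $\mathbb C$.

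Now (7.2) is an affine function vanishing on $S$, so it is zero. Thus $\theta$ has defect at most $\kappa_2$, and $\theta=0$. Finally, all the $\dot p$ vanish by Lemma 5.2(b). ∎

## 8. The smoothable component

Choose a complement $C$ to $I$ in $\mathcal P_2$, and put $O=\mathcal P_{\le1}\oplus C$. The ideals complementary to $O$ form an open neighbourhood of $[A]$ in the Hilbert scheme.

For such an ideal, let $\operatorname{nf}(F)\in O$ be the normal form of $F$, and let $\operatorname{nf}_j(F)$ be its part of degree $j$. The restriction of $\operatorname{nf}$ to $I\oplus\mathcal P_3$ determines multiplication by the variables. It therefore embeds this chart in an affine space, with $[A]$ at the origin.

Call a set of $n$ points *general* if it imposes independent conditions on quadrics and lies on a smooth projective quadric. This is a Zariski open condition. It is nonempty because $n<\dim\mathcal P_{\le2}$. So general sets are dense in $\mathcal H_{n,d}$ for the classical topology.

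**Lemma 8.1.** *Let general sets $Z_\nu$ converge to $[A]$. After passing to a subsequence, there are labelled dilates $Z'_\nu$ of $Z_\nu$ with $(Z'_\nu,\langle(Z'_\nu)^2\rangle)\to\xi_0$.*

*Proof.* The quadrics through $Z_\nu$ have the form
$$\{F+\alpha_\nu(F)+\beta_\nu(F):F\in I_\nu\},\qquad I_\nu\to I.$$
Fix Hermitian metrics. Translate $Z_\nu$ so that $\alpha_\nu$ is orthogonal to all the maps $\partial_v|_{I_\nu}$. We have $(\alpha_\nu,\beta_\nu)\ne0$, because one of the quadrics is smooth. Rescale so that $\|\alpha_\nu\|^2+\|\beta_\nu\|=1$.

A subsequence of these spaces converges to a space $\mathcal Q'$ that maps isomorphically onto $I$. Both normalizations persist in the limit, since $v\mapsto\partial_v|_I$ is injective. So $\mathcal Q'$ is not a translate of $I$.

By semicontinuity, $\mathcal P_{\le1}\mathcal Q'$ has codimension at least $n$. By Lemma 7.2(a), after one further fixed dilation we have $\mathcal Q'=\mathcal Q$.

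A further subsequence of the dilated sets converges in $\operatorname{Hilb}^n(\mathbb P^d)$. The limit has length $n$ and lies on all the quadrics of $\mathcal Q$. By Lemma 5.2(b), it is $Z_0$. ∎

**Proposition 8.2.** $(\mathcal H_{n,d},[A])\cong(\Sigma,\xi_0)$.

*Proof.* If $\xi_0\notin\Sigma$, both germs are empty by Lemma 8.1. Assume $\xi_0\in\Sigma$.

Fix the position of one labelled point, and fix one coordinate of a second point in which it differs from the first. This gives a slice $\Sigma'$ for the dilation action, with $\Sigma\cong\Sigma'\times\mathbb C^{d+1}$ near $\xi_0$. Take $t$ from Proposition 6.2. We show that
$$\Psi(\xi,s,v)=s\,t(\xi)\,Z(\xi)+v$$
extends to an isomorphism $(\Sigma'\times\mathbb C\times\mathbb C^d,(\xi_0,0,0))\to(\mathcal H_{n,d},[A])$.

*Extension.* The module $O\otimes R$ is dual to $\mathcal E$. The module $\mathcal E$ has a basis consisting of some of the evaluations and the $\tilde\eta_g=\rho_g/t$.

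Where $t\ne0$, consider normal forms with respect to $Z(\xi)$. For $F\in\mathcal P_{\le2}$, the function $\operatorname{nf}(F)$ extends holomorphically, as the restriction of $F$ to $\mathcal E$. For any $F\in\mathcal P$, the function $t\operatorname{nf}(F)$ extends holomorphically, because its values on our basis are
$$t\,F(\tilde p_i)\qquad\text{and}\qquad\sum_i\tilde\lambda_{gi}F(\tilde p_i).\tag{8.1}$$

With respect to $st\,Z(\xi)$, a form $F$ of degree $k$ has normal form
$$\sum_{j\le2}(st)^{k-j}\operatorname{nf}_j(F).\tag{8.2}$$
For $F$ in $I$ or $\mathcal P_3$, this is holomorphic and vanishes at $(\xi_0,0)$. So $\Psi$ extends and sends the base point to $[A]$. By density it lands in $\mathcal H_{n,d}$.

*Immersion.* Choose a cubic form $G$ with $\sum_i\lambda_{gi}G(p_i)\ne0$ for some $g$. One exists, since otherwise every $\lambda_g\ell$ would be a relation among the squares of $T_g$.

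By (8.1), the value $\psi\in O$ of $t\operatorname{nf}(G)$ at $\xi_0$ is nonzero. It vanishes on $Z_0$, which spans $\mathbb C^d$. So its quadratic part $\psi_2$ is nonzero.

Suppose that $d\Psi(\dot\xi,\dot s,\dot v)=0$. Note that $st$ vanishes to second order. We read off three groups of coordinates.

- The linear parts of the normal forms of $F\in I$ give $\partial_{\dot v}|_I=0$, so $\dot v=0$.
- The quadratic part of the normal form of $G$ then gives $\dot s\,\psi_2=0$, so $\dot s=0$.
- The quadratic parts of the normal forms of $F\in I$ show that the space of leading forms is constant along $\dot\xi$. By Lemma 7.2(b) and the choice of slice, $\dot\xi=0$.

So $\Psi$ is injective on Zariski tangent spaces. It is therefore a closed embedding of germs.

*Surjectivity.* If the image were a proper subgerm, there would be general sets $Z_\nu\to[A]$ outside it. By Lemma 8.1, along a subsequence,
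$$Z_\nu=c_\nu Z(\xi_\nu)+v_\nu,\qquad \xi_\nu\in\Sigma',\quad\xi_\nu\to\xi_0,\quad t(\xi_\nu)\ne0.$$
All points of $Z_\nu$ tend to the origin, so $c_\nu\to0$ and $v_\nu\to0$. Hence $Z_\nu-v_\nu\to[A]$.

Put $s_\nu=c_\nu/t(\xi_\nu)$. By (8.2), the quadratic part of the normal form of $G$ for $Z_\nu-v_\nu$ is $s_\nu(\psi_2+o(1))$. It tends to zero, so $s_\nu\to0$. Thus $Z_\nu=\Psi(\xi_\nu,s_\nu,v_\nu)$ lies in the image, a contradiction.

Since $\mathcal H_{n,d}$ is reduced, $\Psi$ is an isomorphism. ∎

**Proof of Theorem C.** Propositions 6.2 and 8.2 give the equivalence.

For the algorithmic statement, take $K=1$. Then $V_0$ and $M_0$ have bounded integer entries. The numbers of nodes and links, and hence $|T|,b,q,d,n$, are polynomial in the size of the program. Given a basis $\ell_1,\ell_2,\dots$ of $L$, a suitable $\ell_0$ occurs among the flows $\sum_ja^j\ell_j$ with $a$ an integer between $1$ and $|T|\dim L$. The rest of the construction is a fixed number of stages of rational linear algebra of polynomial size. ∎

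## 9. Proofs of Theorems A and B

The following comparison is essentially known; see [P, BL, LM, JJ]. We include the argument.

**Lemma 9.1.** *For any $n$-dimensional quotient $A$ of $\mathbb C[z_1,\dots,z_d]$, the germs at $A$ of the varieties in Theorem A are equivalent. In particular, they are all empty or all nonempty.*

*Proof.* Identify $A$ with $\mathbb C^n$, with identity element $e$. Let $\mathcal A$ be the closure of the set of multiplications with identity $e$ that are isomorphic to the product algebra $\mathbb C^n$. We compare each germ with that of $\mathcal A$.

*Hilbert scheme.* Multiplications in $\mathcal A$ together with a generating $d$-tuple form an open subset of $\mathcal A\times\mathbb C^{nd}$. This open set is also the bundle over $\mathcal H_{n,d}$ of bases of the quotient algebra beginning with $1$.

*Type A.* The subspaces $\mathfrak a\subset\mathfrak{gl}_n$ for which $a\mapsto ae$ is bijective form a chart of the Grassmannian. This chart is the space of multiplications with right identity $e$, and its Cartan subalgebras correspond to the product algebras. So it meets $\operatorname{Red}(\mathfrak{gl}_n)\cong\operatorname{Red}(\mathfrak{sl}_n)$ in $\mathcal A$.

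*Types B, C, D.* The Levi subalgebra $\mathfrak{gl}_n$ is the stabilizer of a dual pair of maximal isotropic subspaces. Its identity matrix lies in the regular representation of $A$ and acts on this pair by $\pm1$. Extend this element to a local section of the tautological bundle on the Grassmannian.

For a nearby abelian subalgebra, take the sums of the generalized eigenspaces of this section for eigenvalues near $1$ and near $-1$. They form a dual isotropic pair, which varies holomorphically and is preserved by the subalgebra. So $\operatorname{Red}(\mathfrak g)$ is locally the product of $\operatorname{Red}(\mathfrak{gl}_n)$ with the homogeneous space of such pairs.

*Tensors.* For a bilinear map $\mu$ near the multiplication of $A$, the maps $\mu_1=\mu(e,\cdot)$ and $\mu_2=\mu(\cdot,e)$ are invertible. The multiplication
$$\mu'(x,x')=\mu_1^{-1}\mu(\mu_2^{-1}\mu_1x,\,x')$$
has identity $e$. The map $\mu\mapsto(\mu',\mu_1,\mu_2)$ is a local isomorphism onto the product of the space of multiplications with identity $e$ and the manifold $\{\mu_1e=\mu_2e\}$.

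The variety $\sigma_n$ is the closure of the $GL_n^3$-orbit of the product algebra. If $\mu$ lies in this orbit, the left multiplications of $\mu'$ form a space $\gamma\mathfrak h\gamma'$, where $\mathfrak h$ is the diagonal subalgebra. This space contains the identity, so it is a Cartan subalgebra, and $\mu'$ is a product algebra. The converse is clear. Taking closures, $\sigma_n$ is locally $\mathcal A$ times a manifold. ∎

**Proof of Theorem A.** Combine Lemma 2.1, Theorem C and Lemma 9.1. ∎

**Proof of Theorem B.** *Reductions to APS.* A tensor $\mu$ has border rank at most $r$ exactly when $0$ lies in the closure of the image of
$$(a_i,b_i,c_i)_{i\le r}\mapsto\sum_i a_i\otimes b_i\otimes c_i-\mu.$$
We may assume that $r$ is at most the number of entries of $\mu$. So (3) reduces to APS. Problem (2) reduces to (3) by Lemma 9.1.

For (1), form the tensor whose slices are a basis of $\mathfrak a\oplus\mathbb C\,\mathrm{Id}$. It lies in $\sigma_n$ exactly when this space is a limit of spaces $\gamma\mathfrak h\gamma'$. In that case, multiply each approximating space by the inverse of one of its elements, chosen to tend to $\mathrm{Id}$. This produces Cartan subalgebras with the same limit. So (1) reduces to (3).

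*Hardness.* Let $h$ be an instance of APS, and introduce a new variable $x_0$. Represent each gate as a quotient of two forms of the same positive degree, starting from $x_i/x_0$ and $1=x_0/x_0$ and using the usual rules for fractions. Bring the outputs to a common denominator. This gives a program of polynomial size, all of whose gates vanish at $0$, for the homogeneous map
$$f=\bigl(x_0^\delta,\ x_0^\delta\,h(x/x_0)\bigr).$$

Put $y=(1,0,\dots,0)$. By homogeneity,
$$0\in\overline{\operatorname{im}h}\iff y\in\overline{\operatorname{im}f}\iff D(f;y)\ne\varnothing.$$
Theorem C produces in polynomial time an algebra $A$ with $\mathfrak m_A^3=0$ that is smoothable exactly in this case. Lemma 9.1 turns it into equivalent instances of (1) and (3). ∎

**Remark.** Theorem A shows that $\operatorname{Red}(\mathfrak{sl}_n)$ can be singular in codimension one, contrary to an assertion in [IM]. The argument there infers that a boundary subalgebra is a limit of centralizers of regular non-semisimple elements, because its general element is a limit of such elements. This inference fails for subalgebras with no regular element. Such subalgebras can fill a divisor, for example $s=0$ in Proposition 8.2. Smaller divisors of this kind appear in [Ec].
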